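\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Lm}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\bw}{{\bar w}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Interior Estimates for H-minimal Legendrian Graphs in the Heisenberg Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We prove interior area and curvature estimates for H-minimal Legendrian graphs in the Heisenberg group ${\mathbb H}^2$, that is, for solutions $u$ of the fourth order Hamiltonian stationary equation in two variables. The constants depend only on $\sup|Du|$. Nothing is assumed on the Lagrangian angle, the Hessian or the area. It follows that sequences of solutions with bounded gradients subconverge smoothly, as surfaces, to embedded analytic limits. In every dimension we also prove that an entire solution with linear gradient growth and Euclidean volume growth is special Lagrangian.}

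\medskip

\noindent{\bf Math. Class. 53D12, 53D10, 35B45, 35J30, 49Q05}

\medskip

\noindent{\bf Key words.} {\it H-minimal Legendrian surfaces, Hamiltonian stationary equation, curvature estimates, compactness, univalent maps, Liouville theorem.}

\section{Introduction}

Interior estimates and monotonicity formulae are the two basic tools for passing to the limit in geometric variational problems. A monotonicity formula propagates an area bound from one scale to the smaller ones. An interior estimate has to produce such a bound in the first place. The model is the theorem of Heinz \cite{Hei1}: the second fundamental form of a minimal graph in $\R^3$ over a disc of radius $R$ is at most $C/R$ at the centre. The purpose of this work is to obtain an interior estimate for the area functional under the Legendrian constraint.

The Heisenberg group ${\mathbb H}^n$ is $\R^n\times\R^n\times\R$, with coordinates $(x,y,\varphi)$ and contact form
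\[
\alpha=-d\varphi+x\cdot dy-y\cdot dx\ .
\]
The kernel of $\alpha$ carries the metric $|dx|^2+|dy|^2$. A Legendrian submanifold is {\it H-minimal} if it is critical for the volume under compactly supported Legendrian deformations \cite{Oh,SW}. Locally and after a unitary rotation, every Legendrian submanifold is the {\it Legendrian graph}
\[
x\longmapsto\big(x,\ Du(x),\ x\cdot Du(x)-2u(x)\big)
\]
of a function $u$. It projects isometrically onto the Lagrangian submanifold $\Sigma=\{(x,Du(x))\}$ of $\C^n$. It is H-minimal exactly when $u$ solves the {\it Hamiltonian stationary equation}
\begin{equation}\label{HS}
\Delta^\Sigma\theta=0\ ,\qquad\theta:=\sum_{j=1}^n\arctan\lambda_j(D^2u)\ .
\end{equation}
Here the $\lambda_j$ are the eigenvalues and $\theta$ is the {\it Lagrangian angle}. The mean curvature vector of $\Sigma$ is $i\nabla^\Sigma\theta$, and $\Sigma$ is {\it special Lagrangian} when $\theta$ is constant.

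For H-minimal Legendrian surfaces, Schoen and Wolfson \cite{SW} and Rivi\`ere \cite{Riv} bound the area density in a ball by the area of a surrounding annulus. The regularity and compactness theory of \cite{SW,PR} rests on this inequality, and so takes a bound on the area as an input.

For graphs one would like to do without this input. Equation (\ref{HS}) is of fourth order and has no comparison principle, and the known estimates need one of two further hypotheses.

The first is a bound on the Hessian. Under it, Chen and Warren \cite{CW} obtained estimates in several cases. Bhattacharya and Warren \cite{BW} treated all angles for $n=2$, and \cite{BOS} gives the sharp partial regularity in higher dimension.

The second is a restriction on the angle, or a convexity condition. For constant $\theta$ and $n=2$ there are the Hessian estimates of Warren and Yuan \cite{WY}. The result closest to ours is due to Ding \cite[Theorem 1.6]{Di}. He bounds the curvature in terms of $\sup|Du|$, provided that $\theta\ge(n-2)\pi/2$ everywhere or $D^2u\ge-1/\sqrt3$ everywhere. For $n=2$ the first condition forbids $\theta$ to change sign.

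Our main result removes all these hypotheses in dimension two. We write $B_r$ for the ball of radius $r$ centred at the origin of $\R^n$, and $A$ for the second fundamental form of $\Sigma$.

\begin{Th}\label{th-main}{\bf [Interior Estimates]}
For every $K>0$, $0<r<1$ and every integer $j\ge0$ there is a constant $C(K,r,j)$ with the following property. If $u$ is a smooth solution of (\ref{HS}) on $B_1\subset\R^2$ and $|Du|\le K$, then
\begin{equation}\label{main}
\mathrm{Area}\big(\Sigma\cap\{|x|<r\}\big)+\sup_{\Sigma\cap\{|x|<r\}}|\nabla^jA|\le C(K,r,j)\ .
\end{equation}
\hfill$\Box$
\end{Th}

The dependence on $K$ is necessary, as the harmonic functions $\frac K3\Re(x_1+ix_2)^3$ show. The curvature cannot be replaced by the Hessian, because an H-minimal graph can acquire a vertical tangent plane (see \cite{BO} and the discussion after Theorem 1.6 in \cite{Di}). Our second result says that this is the only possible degeneration.

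\begin{Th}\label{th-comp}{\bf [Compactness]}
Let $u_\ell$ be smooth solutions of (\ref{HS}) on $B_1\subset\R^2$ with $u_\ell(0)=0$ and $|Du_\ell|\le K$. Then a subsequence converges in $C^1_{loc}(B_1)$ to a function $u$. The graph of $Du$ is a properly embedded, real analytic, Hamiltonian stationary Lagrangian surface in $B_1\times\R^2$, and the graphs of $Du_\ell$ converge to it smoothly with multiplicity one. The function $u$ is analytic outside a closed set of Hausdorff dimension at most one.\hfill$\Box$
\end{Th}

In particular $Du$ has an interior modulus of continuity which depends only on $K$.

The difficulty comes from the zeros of $\theta$. Where $\theta$ stays away from zero, the rotation of Lewy and Yuan \cite{Yu} turns $\Sigma$ locally into a graph of bounded slope. Across the zeros there is no such rotation. Almost vertical sheets with opposite signs of $\theta$ could then fold onto one another and accumulate area.

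We work in a conformal chart, in which the equation becomes a linear system. The key additional information is that the projection of $\Sigma$ to the $x$-plane is \underbar{injective}. The proof has three steps.
\begin{itemize}
\item A distortion theorem of Koebe type bounds the conformal radius from below wherever $\theta\ne0$ (section~\ref{s-dist}).
\item This excludes vertical limits, and an argument of harmonic measure extends the conclusion to the zeros of $\theta$ (section~\ref{s-coll}). The area bound follows.
\item A study of the Taylor expansion of the limits excludes branch points (section~\ref{s-branch}). The curvature bound follows.
\end{itemize}

These arguments are two-dimensional and their constants are not explicit. We do not prove a volume bound for $n\ge3$. If one is assumed, a different argument gives rigidity in every dimension, again with no restriction on the angle.

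\begin{Th}\label{th-liou}{\bf [Bernstein-Liouville type theorem]}
Let $n\ge2$ and let $u$ be a smooth solution of (\ref{HS}) on $\R^n$ such that
\begin{equation}\label{growth}
\sup_{B_R}|Du|=O(R)\quad\mbox{ and }\quad\mathrm{Vol}\big(\Sigma\cap\{|x|<R\}\big)=O(R^n)\quad\mbox{ as }R\to\infty\ .
\end{equation}
Then $\theta$ is constant.\hfill$\Box$
\end{Th}

The Liouville theorems of Warren \cite{Wa} and Ding \cite{Di} assume semiconvexity or $|\theta|\ge(n-2)\pi/2$.

\section{Preliminaries}

Until section~\ref{s-liou} we take $n=2$. Replacing $u$ by $s^{-2}u(sx)$ with $s<1$ close to $1$, we may assume that $u$ is smooth on $\overline{B_1}$. Let ${\cal G}(K)$ be the set of such solutions with $|Du|\le K$. We put
\[
X:=x_1+ix_2\ ,\qquad Y:=y_1+iy_2\ ,\qquad\beta:=\theta/2\in(-\pi/2,\pi/2)\ .
\]
We write $\D_r=\{w\in\C:|w|<r\}$ and $\D=\D_1$. The graph $\Sigma$ over $B_1$, oriented by $x$, is conformally a disc. A {\it chart centred at} $p\in\Sigma$ is a positively oriented conformal diffeomorphism $\D\to\Sigma$ which sends $0$ to $p$.

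Let $e$ and $ie$ be unit eigenvectors of $D^2u$ at some point, with eigenvalues $\tan\theta_1$ and $\tan\theta_2$. Let $\xi_1,\xi_2$ be the corresponding orthonormal coframe of $\Sigma$. Then
\[
dX=e\,(\cos\theta_1\,\xi_1+i\cos\theta_2\,\xi_2)\ ,\qquad dY=e\,(\sin\theta_1\,\xi_1+i\sin\theta_2\,\xi_2)\ .
\]
The form $\xi=\xi_1+i\xi_2$ is a multiple of $dw$. Define $a$ and $b$ by $a\,dw=e\cos\frac{\theta_1-\theta_2}2\,\xi$ and $\bar b\,d\bw=e\sin\frac{\theta_1-\theta_2}2\,\bar\xi$. We obtain
\begin{equation}\label{rep}
\left\{\begin{array}{l}
dX=\cos\beta\ a\,dw-\sin\beta\ \bar b\,d\bw\\[2mm]
dY=\sin\beta\ a\,dw+\cos\beta\ \bar b\,d\bw\ .
\end{array}\right.
\end{equation}
This is a form of the Weierstrass representation of H\'elein and Romon \cite{HR}. The form $a\,dw$ does not depend on the chart. The induced metric is $(|a|^2+|b|^2)|dw|^2$, and the Jacobian of $X$ is
\[
J:=|X_w|^2-|X_\bw|^2=\cos^2\beta\,|a|^2-\sin^2\beta\,|b|^2>0\ .
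\]
For a given harmonic function $\beta$, the existence of $a$ and $b$ satisfying (\ref{rep}) is equivalent to the complex linear system
\begin{equation}\label{sys}
\sin\beta\,X_w=\cos\beta\,Y_w\ ,\qquad\cos\beta\,X_\bw=-\sin\beta\,Y_\bw\ .
\end{equation}
For any solution of (\ref{sys}) put $V:=\cos\beta\,X+\sin\beta\,Y$ and $W:=-\sin\beta\,X+\cos\beta\,Y$. Then
\[
V_w=a+\beta_wW\ ,\quad V_\bw=\beta_\bw W\ ,\quad W_w=-\beta_wV\ ,\quad W_\bw=\bar b-\beta_\bw V\ .
\]
Since $\beta_{w\bw}=0$, it follows that
\begin{equation}\label{schr}
\Delta V+|\nabla\beta|^2V=0\ ,\qquad\Delta W+|\nabla\beta|^2W=0\ ,
\end{equation}
and
\begin{equation}\label{dirac}
a_\bw=-\beta_w\,\bar b\ ,\qquad b_\bw=\beta_w\,\bar a\ .
\end{equation}
Where $0<|\beta|<\pi/2$, equations (\ref{rep}) and (\ref{dirac}) give an equation for $X$ alone:
\begin{equation}\label{eqX}
X_{w\bw}=-\tan\beta\ \beta_\bw\,X_w+\cot\beta\ \beta_w\,X_\bw\ .
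\end{equation}

Now take $u_\ell\in{\cal G}(K)$ and charts centred at points $p_\ell$ with $|x(p_\ell)|\le r<1$. The functions $\beta_\ell$ are harmonic and bounded, and $V_\ell$, $W_\ell$ are bounded. By (\ref{schr}), the triples $(X_\ell,Y_\ell,\beta_\ell)$ are bounded in $C^\infty_{loc}(\D)$ in terms of $K$.

We call any subsequential limit $(X,Y,\beta)$ a {\it limit configuration}. It is real analytic and satisfies (\ref{rep}), together with
\[
|X|\le1\ ,\qquad|X(0)|<1\ ,\qquad|Y|\le K\ ,\qquad|\beta|\le\pi/2\ .
\]
Where $(a,b)\ne0$ it is a conformal Lagrangian immersion with angle $2\beta$. Our task is to show that it does not degenerate. At this stage it could even be constant.

We say that a smooth map $Z$ from a disc, or from $\C$, to $\C$ is {\it weakly univalent} if on each compact subdisc it is a $C^1$ limit of smooth injective maps with positive Jacobian. Such a map has the following properties.
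\begin{itemize}
\item[(U1)] Its Jacobian $J_Z$ is nonnegative.
\item[(U2)] It is injective on $\{J_Z>0\}$.
\item[(U3)] If $Z_w$ does not vanish on a circle, its winding number on that circle is zero.
\end{itemize}
For (U2), a value taken at two regular points would be taken near both by the approximating maps. For (U3), the $w$-derivatives of the approximating maps have no zeros.

In a limit configuration $X$ is weakly univalent. By rescaling, so is the lowest nonzero homogeneous term in the Taylor expansion of $X-X(w_0)$ at any point $w_0$.

\section{Distortion Estimate and Lower Bound of the Conformal Radius.}\label{s-dist}

For harmonic maps the next lemma is contained in the work of Clunie and Sheil-Small \cite{CS}. Univalent solutions of differential inequalities of this kind were studied by Heinz \cite{Hei2}. We need a version with no normalization of the image and no bound on the dilatation. The proof uses the rescaling method of Zalcman \cite{Za}.

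\begin{Lm}\label{lm-koebe}
There is a universal constant $C$ with the following property. Let $X:\D_{3/4}\to\C$ be smooth and injective, with $|X_\bw|<|X_w|$ and $|X_{w\bw}|\le5|X_w|$. Then
\[
C^{-1}|X_w(0)|\le|X_w(w)|\le C\,|X_w(0)|\qquad\mbox{for }|w|\le1/2\ .
\]
\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-koebe}.}
The function $f=\log X_w$ satisfies $|f_\bw|\le5$. The Cauchy transform $S$ of $f_\bw$ is therefore bounded in $C^{0,1/2}$ by a universal constant, and $F:=f-S$ is holomorphic. It suffices to bound
\[
M:=\max_{|w|\le2/3}\,(2/3-|w|)\,|F'(w)|\ .
\]
Suppose that $M_\ell\to\infty$ for a sequence $X_\ell$, the maximum being attained at $w_\ell$. Put $\tau_\ell:=1/F_\ell'(w_\ell)$, which tends to $0$.

On $|\zeta|<M_\ell$ the derivative of $F_\ell(w_\ell+\tau_\ell\zeta)$ has modulus at most $(1-|\zeta|/M_\ell)^{-1}$, and it equals $1$ at $\zeta=0$. By Montel's and Liouville's theorems it converges locally uniformly to $1$. The $S_\ell$ are equicontinuous, so the injective maps
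\[
Z_\ell(\zeta):=\frac{X_\ell(w_\ell+\tau_\ell\zeta)-X_\ell(w_\ell)}{\tau_\ell\ \partial_wX_\ell(w_\ell)}
\]
satisfy $\partial_\zeta Z_\ell\to e^\zeta$ locally uniformly. Moreover $|\partial_{\bar\zeta}Z_\ell|<|\partial_\zeta Z_\ell|$ and $\Delta Z_\ell\to0$ locally uniformly. A subsequence thus converges in $C^1_{loc}(\C)$ to a harmonic map. By Liouville's theorem this map is $e^\zeta+\overline{c\,e^\zeta}$ plus a constant, with $|c|\le1$. After an orientation preserving similarity in the target and a translation in $\zeta$, we may assume
\[
\Re Z_\ell\longrightarrow\Re e^\zeta\qquad\mbox{in }C^1_{loc}(\C)\ .
\]
We show that this is incompatible with injectivity, even when $|c|=1$.

Fix $\ell$ large. For $j=-1,0,1$ consider the segment
\[
I_j:=\{is\ :\ |s-\pi/2-j\pi|\le\pi/4\}\ .
\]
For $|t|\le1/2$ there is a unique $\zeta_j(t)\in I_j$ at which $\Re Z_\ell=t$, and it depends continuously on $t$. Put $P_j(t):=\Im Z_\ell(\zeta_j(t))$. By injectivity these three numbers are distinct, so their order does not depend on $t$.

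The level set $\{\Re e^\zeta=1/2\}$ contains a regular arc from $-i\pi/3$ to $i\pi/3$, along which $\Im e^\zeta$ increases. Close to it lies an arc $\Gamma_+$ of $\{\Re Z_\ell=1/2\}$ which joins $\zeta_{-1}(1/2)$ to $\zeta_0(1/2)$ and avoids $I_1$. Since $Z_\ell$ has positive Jacobian, $\Im Z_\ell$ increases along $\Gamma_+$. Hence $P_{-1}<P_0$. Furthermore $Z_\ell(\Gamma_+)$ is the whole vertical segment between the images of the endpoints. By injectivity, $P_1$ does not lie between $P_{-1}$ and $P_0$.

The same argument applies to the arc of $\{\Re e^\zeta=-1/2\}$ from $4\pi i/3$ to $2\pi i/3$. It shows that $P_1<P_0$ and that $P_{-1}$ does not lie between $P_1$ and $P_0$. But the larger of $P_{-1}$ and $P_1$ lies between the smaller one and $P_0$. This contradiction proves the lemma.\hfill$\Box$

\medskip

The next estimate does not involve $K$.

\begin{Lm}\label{lm-radius}
For every $t>0$ there is $c(t)>0$ such that, for every $u\in{\cal G}(K)$ and every chart,
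\begin{equation}\label{radius}
(1-|w|^2)\,|a(w)|\ge c(t)\,\big(1-|X(w)|\big)\qquad\mbox{whenever }|\beta(w)|>t\ .
\end{equation}
The same inequality holds for every limit configuration.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-radius}.}
The last assertion follows by passing to the limit. Let $p\in\Sigma$ be the point under consideration. Replacing $u$ by $-u$ if necessary, we may assume $\beta(p)>t$.

Put $\delta:=t/2$ and let $U$ be the component of $\{\beta>\delta\}$ which contains $p$. It is simply connected by the maximum principle. In the rest of this proof $w$ denotes a conformal coordinate identifying $U$ with $\D$. The function
\[
\rho:=(1-|w|^2)\,|a|
\]
on $U$ does not depend on the choice of this coordinate. By the Schwarz lemma it is at most the left side of (\ref{radius}). We shall construct a chain of points leading from $p$ to $\partial\Sigma$ along which $\rho$ decays geometrically.

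Take any point of $U$ as the origin of $w$. Both $\beta$ and $\pi/2-\beta$ are positive harmonic functions, so
\[
|\beta_w|\le\frac{\min(\beta,\pi/2-\beta)}{1-|w|^2}\ ,\qquad\mbox{hence}\quad(\tan\beta+\cot\beta)\,|\beta_w|\le5\quad\mbox{on }\D_{3/4}\ .
\]
By (\ref{eqX}), lemma~\ref{lm-koebe} applies to $X$. Since $X_w=a\cos\beta$ and $\nabla\log\cos\beta$ is bounded on $\D_{3/4}$, we get
\begin{equation}\label{comp}
C^{-1}|a(0)|\le|a|\le C\,|a(0)|\quad\mbox{ and }\quad|X-X(0)|\le C\rho(0)\qquad\mbox{on }\overline{\D_{1/2}}\ .
\end{equation}

Denote by $\langle\cdot\rangle$ the mean value on $|w|=1/2$. By (\ref{dirac}) and $J>0$,
\[
|(\log a)_\bw|\le|\beta_w|\cot\beta\le|\beta_w|/\delta\ .
\]
The Cauchy-Pompeiu formula then gives
\begin{equation}\label{mean}
\langle\log|a|\rangle-\log|a(0)|\ \le\ \delta^{-1}\sup_{\D_{1/2}}|\beta_w|\ \le\ \frac18+L\,\big\langle(\beta-\beta(0))^2\big\rangle\ .
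\end{equation}
The second inequality holds for some $L=L(\delta)$. Indeed, the harmonic functions on $\D$ bounded by $\pi/2$ form a normal family, and those which are constant on $|w|=1/2$ are constant.

Put $\Phi:=\log\rho-L\beta^2$. Since $\langle\beta^2\rangle=\beta(0)^2+\langle(\beta-\beta(0))^2\rangle$ and $\log(3/4)<-1/4$, inequality (\ref{mean}) yields
\[
\langle\Phi\rangle\le\Phi(0)-1/8\ .
\]
By (\ref{comp}) we have $|\Phi-\Phi(0)|\le C_1(\delta)$ on $|w|=1/2$. Choose $\varepsilon\in(0,1)$ with $\varepsilon C_1\le1$ and $\varepsilon C_1^2\le1/16$. The inequality $e^s\le1+s+s^2$ for $|s|\le1$ gives
\[
\langle e^{\varepsilon\Phi}\rangle\le q\,e^{\varepsilon\Phi(0)}\ ,\qquad q:=1-\varepsilon/16\ .
\]
On the other hand $\langle\beta-\delta\rangle=\beta(0)-\delta$. Therefore the function
\[
\Psi:=\frac{e^{\varepsilon\Phi}}{\beta-\delta}
\]
is at most $q\,\Psi(0)$ at some point of the circle $|w|=1/2$.

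Starting from $p_0=p$ and iterating, we obtain points $p_j\in U$ with
\[
\Psi(p_j)\le q^j\,\Psi(p)\ ,\qquad|x(p_{j+1})-x(p_j)|\le C\rho(p_j)\ .
\]
As $\beta$ is bounded and $\beta(p)-\delta\ge\delta$, it follows that $\rho(p_j)\le C(t)\,q^{j/\varepsilon}\rho(p)$. Hence $x(p_j)$ converges to a point $x_\infty$ with $|x_\infty-x(p)|\le C(t)\rho(p)$. It remains to show that $|x_\infty|=1$.

Suppose not. Then $p_j$ converges to a point of $\Sigma$. In a fixed chart of $\Sigma$, let $d_j$ be the Euclidean distance from $p_j$ to the complement of $U$. Since $a\neq0$, the Schwarz lemma gives $\rho(p_j)\ge c\,d_j$ with $c>0$ independent of $j$. Thus $d_j\to0$. For large $j$ the nearest point of the complement then lies in $\{\beta=\delta\}$, so that $\beta(p_j)-\delta\le C d_j$. It follows that $\Psi(p_j)\ge c\,d_j^{\varepsilon-1}$, which contradicts $\Psi(p_j)\to0$.\hfill$\Box$

\section{Non-Collapsing of the Projection.}\label{s-coll}

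We first exclude vertical limits whose angle is not identically zero. Such a limit would contain a vertical half-line, which the bound on $Du$ forbids.

\begin{Lm}\label{lm-wall}
If a limit configuration has $\beta\not\equiv0$, then $J\not\equiv0$.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-wall}.}
Assume $J\equiv0$. There is a point $w_0$ close to $0$ with $|X(w_0)|<1$ and $\beta(w_0)\ne0$, say $\beta(w_0)>0$.

If $\beta\equiv\pi/2$, then $b\equiv0$, $X$ is constant, and $Y$ is holomorphic with $Y_w=a$. By (\ref{radius}), $|Y_w|\ge c/(1-|w|^2)$. This is impossible, since a bounded holomorphic function satisfies $\int_\D(1-|w|^2)|Y_w|^2<\infty$.

Otherwise $\beta<\pi/2$ everywhere. On the open set $O:=\{\beta>0,\ |X|<1\}$ we have $a\ne0$ by (\ref{radius}). So $(X,Y)$ is an immersion on $O$ and $dX$ has rank exactly one there. Locally $X=\gamma(s)$, where $s$ is a submersion and $\gamma$ is a plane curve of unit speed and curvature $\kappa$. The Lagrangian condition says that the component of $Y$ along $\gamma'$ depends only on $s$. Hence
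\[
Y=h(s)\,\gamma'(s)+\tau\,i\gamma'(s)\ ,
\]
and $(s,\tau)$ are local coordinates. The tangent plane is spanned by $(0,i\gamma')$ and $(\gamma',(h'-\kappa\tau)\gamma')$. Its Lagrangian angle therefore satisfies
\[
\cot2\beta=\kappa(s)\,\tau-h'(s)\ .
\]
Thus, along a level curve of $X$ in $O$ parametrized by arclength, $Y$ runs along a straight line with unit speed and $\cot2\beta$ is affine.

Follow the level curve through $w_0$ in a direction in which $\cot2\beta$ does not increase. Along it $X=X(w_0)$ and $\beta\ge\beta(w_0)$. By (\ref{radius}) its hyperbolic length is at most a constant times its arclength. So in finite time it stays in a compact subset of $O$, and it can be continued for all times. This contradicts $|Y|\le K$.\hfill$\Box$

\begin{Lm}\label{lm-coll}
Every limit configuration has $J\not\equiv0$. Moreover, for $r<1$ there is $\varrho=\varrho(K,r)<1$ such that, for every $u\in{\cal G}(K)$ and in a chart centred above $x=0$,
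\begin{equation}\label{proper}
X^{-1}(\overline{B_r})\subset\overline{\D_\varrho}\ .
\end{equation}
\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-coll}.}
We begin with a covering remark. For $p\in\Sigma$ let ${\cal B}_s(p)$ be the image of $\D_s$ in a chart centred at $p$. This is a ball for the hyperbolic metric. Let $E\subset\Sigma$, and suppose that $X({\cal B}_{1/2}(p))$ has area at least $c>0$ for every $p\in E$. Since $X$ is injective with values in $B_1$, a disjoint family of such balls has at most $\pi/c$ members. Taking a maximal one, we see that $E$ is covered by at most $\pi/c$ balls ${\cal B}_{4/5}(p)$ with centres in $E$.

By lemma~\ref{lm-wall}, analyticity and compactness, the remark applies to the sets
\begin{equation}\label{Et}
E_{r',t}:=\{|x|\le r',\ |\beta|\ge t\}\ ,\qquad r'<1\ ,\quad t>0\ ,
\end{equation}
with a constant $c$ depending only on $K$, $r'$ and $t$.

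Suppose now that $(X_\ell,Y_\ell,\beta_\ell)$ converges to a limit configuration with $J\equiv0$. By lemma~\ref{lm-wall}, $\beta\equiv0$. Then $X_\bw=0$, so $X$ is equal to a constant $x_0$.

Fix $|x_0|<r'<1$. Let $\psi_\ell$ be a conformal map from $\D$ onto $X_\ell^{-1}(B_{r'})$ with $\psi_\ell(0)=0$. It is smooth up to the boundary. We denote composition with $\psi_\ell$ by a hat. By the Schwarz lemma, $\hat X_\ell\to x_0$ and $\hat\beta_\ell\to0$ locally uniformly in $\D$.

We claim that
\begin{equation}\label{bdry}
\hat\beta_\ell\longrightarrow0\qquad\mbox{in }L^2(\partial\D)\ .
\end{equation}
Fix $t>0$. The set $\{\zeta\in\partial\D:|\hat\beta_\ell(\zeta)|\ge t\}$ is mapped by $\psi_\ell$ into $E_{r',t}$. So it is mapped into a bounded number of balls ${\cal B}_{4/5}(z)$ with $|\beta_\ell(z)|\ge t$. Since $\beta_\ell\to0$ locally uniformly, these centres satisfy $|z|\to1$.

The Green function $g_z(w)=\log|(1-\bar zw)/(w-z)|$ is at least $\log(5/4)$ on ${\cal B}_{4/5}(z)$. The function $g_z\circ\psi_\ell$ is positive and superharmonic, so its mean on $\partial\D$ is at most $g_z(0)=\log(1/|z|)$. This tends to $0$. Hence $\hat\beta_\ell\to0$ in measure on $\partial\D$, and (\ref{bdry}) follows.

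Green's formula and (\ref{bdry}) give
\[
\int_\D(1-|w|^2)\,|\nabla\hat\beta_\ell|^2\le\int_{\partial\D}\hat\beta_\ell^2\longrightarrow0\ .
\]
Let $h=w^j$ or $h=\bw^j$, with $j\ge0$. By Green's formula and (\ref{schr}),
\[
2\int_{\partial\D}\hat V_\ell\,h=4(j+1)\int_\D\hat V_\ell\,h-\int_\D(1-|w|^2)\,|\nabla\hat\beta_\ell|^2\,\hat V_\ell\,h\ .
\]
The functions $\hat V_\ell$ are bounded and converge to $x_0$ in $\D$. We conclude that their boundary values converge weakly in $L^2(\partial\D)$ to the constant $x_0$. By (\ref{bdry}) and $|Y_\ell|\le K$, so do those of $\hat X_\ell$.

But $\hat X_\ell$ maps $\partial\D$ homeomorphically onto $\partial B_{r'}$, so these boundary values have total variation $2\pi r'$. By Helly's theorem a subsequence converges almost everywhere, to a function of modulus $r'>|x_0|$. This contradiction proves the first assertion.

By compactness again, the covering remark now applies to the whole set $\{|x|\le r\}$, with $c=c(K,r)$. This set is connected, so its hyperbolic diameter is bounded in terms of $K$ and $r$. This is (\ref{proper}).\hfill$\Box$

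\section{Absence of Branch Points.}\label{s-branch}

We first determine the leading term of a solution of (\ref{sys}) at a zero of $\beta$.

\begin{Lm}\label{lm-lead}
Let $\beta=\Re w^m$ with $m\ge1$. Let $(X,Y)$ be an analytic solution of (\ref{sys}) near $0$ with $X(0)=0$ and $X\not\equiv0$. Let $X_0$ be the lowest nonzero homogeneous term of $X$, let $N$ be its degree, and put $k:=N-m$. Then
\begin{equation}\label{lead}
X_0=c_1\,w^N+c_2\left(\frac{w^m\,\bw^k}{k}+\frac{\bw^N}{N}\right)\ ,
\end{equation}
where the second term is absent if $k\le0$. If $c_2\ne0$, then $b$ vanishes at $0$ to order exactly $k-1$.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-lead}.}
We have $X_\bw=-\bar b\sin\beta$. If $k\le0$, this shows that $X_0$ is holomorphic. If $k\ge1$, it shows that $b$ has order at least $k-1$. Since $a=X_w/\cos\beta$ has order at least $N-1$, so has $b_\bw$ by (\ref{dirac}). The term of degree $k-1$ of $b$ is therefore holomorphic. Hence $\partial_\bw X_0=c_2(w^m+\bw^m)\bw^{k-1}$, and (\ref{lead}) follows by integration.\hfill$\Box$

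\begin{Lm}\label{lm-branch}
In a limit configuration, $(a,b)\ne(0,0)$ at every point where $|X|<1$.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-branch}.}
Suppose that $a=b=0$ at such a point. By (\ref{radius}), $\beta$ vanishes there. If $\beta\equiv0$, then $X$ is holomorphic, it is nonconstant by lemma~\ref{lm-coll}, and its critical point contradicts (U3).

So we can choose a local conformal coordinate, centred at the point, in which $\beta=\Re w^m$. We subtract a constant so that $X(0)=0$, and apply lemma~\ref{lm-lead}. We have $N\ge2$ and $X_0$ is weakly univalent, so (U3) forces $c_2\ne0$. Since $b(0)=0$, this gives
\[
k\ge2\ .
\]

\noindent{\it Step 1: $m=k$, and $X_0$ is a multiple of $\beta^2$.}
Put $c:=Nc_1/c_2$. At $w=e^{i\phi}$ we have
\[
c_2^{-1}\,\partial_wX_0=e^{i(m-k-1)\phi}\Big(\frac mk+c\,e^{2ik\phi}\Big)\ ,\qquad|c_2^{-1}\,\partial_\bw X_0|=2\,|\cos m\phi|\ .
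\]
Thus (U1) reads
\begin{equation}\label{ineq}
\Big|\frac mk+c\,e^{2ik\phi}\Big|\ge2\,|\cos m\phi|\qquad\mbox{for all }\phi\ .
\end{equation}
If $|c|>m/k$, the winding number of $\partial_wX_0$ is $m+k-1>0$, against (U3).

If $|c|<m/k$, the winding number is $m-k-1$, so (U3) gives $m=k+1\ge3$. At the angles $\phi=j\pi/m$ the right side of (\ref{ineq}) equals $2$, while $e^{2ik\phi}$ runs through all the $m$-th roots of unity. For one of these angles $\Re(c\,e^{2ik\phi})\le-|c|/2$. The square of the left side is then at most
\[
(m/k)^2-|c|\,m/k+|c|^2\le(m/k)^2\le9/4\ ,
\]
a contradiction.

Hence $|c|=m/k$. The left side of (\ref{ineq}) then vanishes at two angles which differ by $\pi/k$. So does $\cos m\phi$, and therefore $k$ divides $m$. It follows that $X_0$ is invariant under the rotation $w\mapsto e^{2\pi i/k}w$. By (U2) its Jacobian vanishes identically, that is, (\ref{ineq}) is an equality. Comparing the maxima of the two sides gives $m=k$, and then $\phi=0$ gives $c=1$. Thus $X_0=2c_2\beta^2/k$. Multiplying $(X,Y)$ by a complex constant, we may assume
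\[
X_0=\beta^2\ .
\]

\noindent{\it Step 2: splitting into invariant and non-invariant parts.}
Put $\Theta:=w^k=\beta+i\beta^*$. The rotations of order $k$ preserve $\beta$, and hence preserve the linear system (\ref{sys}). Averaging $(X,Y)$ over them, we write
\[
X=F(\Theta)+\tilde X\ ,
\]
where both terms come from solutions of (\ref{sys}) and $\tilde X$ has average zero.

In the variable $\Theta$, equation (\ref{schr}) reads $\Delta V+V=0$, and bounded solutions extend analytically across $\Theta=0$. So $F$ is real analytic, and $F=\beta^2+O(|\Theta|^3)$. Let $\nu$ be the order of vanishing of its Jacobian $J_F$ at $0$. It is an integer or $+\infty$.

If $\tilde X\equiv0$, then (U2) gives $J\equiv0$, against lemma~\ref{lm-coll}. So $\tilde X$ has a leading term $\tilde X_0$, of degree $\tilde N>2k$ in $w$. By lemma~\ref{lm-lead},
\[
\tilde X_0=\tilde c_1\,w^{\tilde N}+\tilde c_2\left(\frac{w^k\,\bw^{\tilde N-k}}{\tilde N-k}+\frac{\bw^{\tilde N}}{\tilde N}\right)\ .
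\]
This term is nonzero and has average zero, so $k$ does not divide $\tilde N$. Thus $\mu:=\tilde N/k$ is larger than $2$ and is not an integer. In particular $\mu\ne\nu$.

The polynomial $P:=\Im\tilde X_0$ is not zero. Indeed the monomial $w^{\tilde N-k}\bw^k$ does not occur in $\tilde X_0$, so $P=0$ would force $\tilde c_2=0$ and then $\tilde c_1=0$.

Nor is $\partial P/\partial\beta^*$ identically zero. Otherwise $P$ would be a nonzero multiple of $\beta^\mu$ on a sector of $\{\beta>0\}$. This is impossible for a polynomial, because $\beta$ has a simple zero along the sides of the sector and $\mu$ is not an integer.

Consider $X=x_1+ix_2$ as a $k$-valued function of $\Theta$. On each branch $\tilde X=O(|\Theta|^\mu)$ and $\nabla\tilde X=O(|\Theta|^{\mu-1})$. Also $\nabla F=\nabla\beta^2+O(|\Theta|^2)$. Since $\mu>2$, the Jacobian ${\cal J}$ of $X$ with respect to $(\beta,\beta^*)$ satisfies
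\begin{equation}\label{jac}
{\cal J}=J_F+2\beta\,\frac{\partial P}{\partial\beta^*}+o(|\Theta|^\mu)\ .
\end{equation}
The middle term is homogeneous of degree $\mu$.

\medskip

\noindent{\it Step 3: conclusion.}
Suppose first that $\nu>\mu$. Then the middle term of (\ref{jac}) is the leading one. It is not identically zero and its sum over the $k$ branches vanishes. So it is negative somewhere, against (U1).

Suppose now that $\nu<\mu$. Choose $\Theta_0$ of modulus one, with $\Re\Theta_0\ne0$, at which the leading term of $J_F$ is not zero. For a small fixed $\varepsilon$ and $s\to0$, let $Q_s$ be the square of centre $s\Theta_0$ and side $\varepsilon s$, with sides parallel to the axes. By (\ref{jac}) and (U1), on each of the $k$ branches over $Q_s$ we have
\[
{\cal J}\ge C^{-1}s^\nu\ ,\qquad C^{-1}s\le|\partial_\beta x_1|\le Cs\ ,\qquad|\partial_{\beta^*}x_1|+|\nabla x_2|=o(s)\ .
\]
Moreover $X(s\Theta_0)=F(s\Theta_0)+O(s^\mu)$.

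The level set $\{x_1=\Re F(s\Theta_0)\}$ in $Q_s$ is therefore a graph over the whole $\beta^*$-side of the square. Its midpoint is at distance $O(s^{\mu-1})$ from $s\Theta_0$, so there $x_2=\Im F(s\Theta_0)+O(s^\mu)$. Along this graph
\[
\frac{dx_2}{d\beta^*}=\frac{\cal J}{\partial_\beta x_1}
\]
has constant sign and modulus at least $C^{-2}s^{\nu-1}$. Since $s^\mu=o(s^\nu)$, the function $x_2$ takes the value $\Im F(s\Theta_0)$ on the graph.

So each of the $k\ge2$ branches of $X$ takes the value $F(s\Theta_0)$ at a point where the Jacobian is positive. This contradicts (U2) and proves the lemma.\hfill$\Box$

\section{Proof of the main theorem~\ref{th-main} and of theorem~\ref{th-comp}.}

Let $u\in{\cal G}(K)$ and take a chart centred above $x=0$. By (\ref{proper}) and the interior estimates for (\ref{schr}),
\[
\mathrm{Area}\big(\Sigma\cap\{|x|<r\}\big)\le\int_{\D_\varrho}\big(|a|^2+|b|^2\big)\le C(K,r)\ .
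\]
Suppose that the curvature bound fails. Then there are $u_\ell\in{\cal G}(K)$ and points $p_\ell$ with $|x(p_\ell)|\le r$ and $|\nabla^jA|(p_\ell)\to\infty$. In charts centred at $p_\ell$, a subsequence converges smoothly to a limit configuration. By lemma~\ref{lm-branch} this limit is an immersion at $0$. So $|\nabla^jA|(p_\ell)$ stays bounded along the subsequence, a contradiction. Theorem~\ref{th-main} is proved.\hfill$\Box$

\medskip

We turn to theorem~\ref{th-comp}. Rescaling by factors $s_\ell\uparrow1$ does not affect the conclusion, so we may assume $u_\ell\in{\cal G}(2K)$. Take charts centred above $x=0$ and a limit configuration $(X,Y,\beta)$. Put $\Omega:=X^{-1}(B_1)$. By (\ref{proper}) the map $X:\Omega\to B_1$ is proper and onto. By lemma~\ref{lm-branch}, $(X,Y)$ is an immersion on $\Omega$.

We claim that $X$ is injective on $\Omega$. Suppose that $X(w_1)=X(w_2)=x\in B_1$ with $w_1\ne w_2$. The preimages under $X_\ell$ of the segments $[X_\ell(w_1),X_\ell(w_2)]$ stay in a compact set. They subconverge to a continuum in $X^{-1}(x)$ which contains $w_1$ and $w_2$. Since $J\not\equiv0$, the set $X^{-1}(x)$ is then a compact real analytic set of dimension one.

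Such a set is a finite graph whose vertices all have even valence \cite{Su}, so it contains a Jordan curve $\Gamma$. The injective map $X_\ell$ sends the interior of $\Gamma$ into the convex hull of $X_\ell(\Gamma)$, which shrinks to $x$. Thus $X$ is constant on an open set, against $J\not\equiv0$. The claim is proved.

Hence $X:\Omega\to B_1$ is a homeomorphism, and (\ref{proper}) shows that $X_\ell^{-1}\to X^{-1}$ locally uniformly. It follows that $Du_\ell=Y_\ell\circ X_\ell^{-1}$ converges locally uniformly to $Y\circ X^{-1}$, and so $u_\ell\to u$ in $C^1_{loc}$.

The graph of $Du$ is the image of the proper analytic embedding $(X,Y)|_\Omega$, whose Lagrangian angle $2\beta$ is harmonic. The convergence is smooth and of multiplicity one by (\ref{proper}). Finally, $u$ is analytic outside the image under $X$ of $\Omega\cap\{J=0\}$. This image is closed in $B_1$ and has dimension at most one.\hfill$\Box$

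\section{Proof of the Bernstein-Liouville theorem~\ref{th-liou}}\label{s-liou}

Now $n\ge2$ is arbitrary, and we write $\Sigma_r:=\Sigma\cap\{|x|<r\}$. We follow the scheme of Bombieri and Giusti \cite{BG}, in which a decay of the oscillation is deduced from the indecomposability of limits. Ding \cite{Di} uses indecomposability in a related way. Here it is supplied by the following theorem of Fu \cite{Fu}.

\begin{quote}
Let $U\subset\R^n$ be open and let $T$ be a locally integral $n$-current in $U\times\R^n$ with $\partial T=0$. Suppose that $T$ vanishes on all multiples of the symplectic form, that its support is compact above each compact subset of $U$, and that $T(f\,dx_1\wedge\dots\wedge dx_n)=0$ for every test function $f(x,y)$. Then $T=0$.
\end{quote}

\begin{Lm}\label{lm-osc}
For all $n$, $K$ and $M$ there is $\varepsilon>0$ with the following property. If $u$ is a smooth solution of (\ref{HS}) on $B_4\subset\R^n$ with $|Du|\le K$ and $\mathrm{Vol}(\Sigma_4)\le M$, then
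\[
\osc_{B_{1/2}}\theta\le(1-\varepsilon)\,\osc_{B_4}\theta\ .
\]
\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-osc}.}
We may assume that $\theta$ is not constant. Let $h$ be an affine function of $\theta$ with infimum $0$ and supremum $1$ on $B_4$. Replacing $h$ by $1-h$ if necessary, we may assume that $\{h\le1/2\}$ occupies at least half of $B_2$ for the Lebesgue measure.

The functions $v_j:=\big(1-2^j(1-h)\big)_+$ are subharmonic on $\Sigma$ and take values in $[0,1]$. Caccioppoli's inequality gives $\int_{\Sigma_2}|\nabla^\Sigma v_j|^2\le CM$. Put $m_j:=\mathrm{Vol}(\Sigma_2\cap\{v_j>0\})$. Then
\[
\int_{\Sigma_2\cap\{0<v_j<1/2\}}|\nabla^\Sigma v_j|\le C\sqrt{M\,(m_j-m_{j+1})}\ .
\]
Given an integer $\ell\ge1$, there is $j\in[\ell,2\ell-1]$ with $m_j-m_{j+1}\le M/\ell$. The coarea formula then provides a regular value $c$ of $h$ with
\begin{equation}\label{slice}
1-2^{-\ell}<c<1-2^{-2\ell}\ ,\qquad{\cal H}^{n-1}\big(\Sigma_2\cap\{h=c\}\big)\le CM/\sqrt\ell\ .
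\end{equation}
We claim that
\begin{equation}\label{small}
\mathrm{Vol}\big(\Sigma_1\cap\{v_{2\ell}>0\}\big)\longrightarrow0\quad\mbox{as }\ell\to\infty\ ,\quad\mbox{uniformly in }u\ .
\end{equation}
Take any sequence $u_\ell$ of such solutions. Let $T_\ell$ be the current of integration on $\Sigma_2\cap\{h>c\}$ for $u_\ell$, with $c$ as in (\ref{slice}). By the Federer-Fleming compactness theorem, every subsequence has a further subsequence which converges in $B_2\times\R^n$. The limit $T$ is an integral Lagrangian cycle supported in $\{|y|\le K\}$.

By (\ref{slice}), the sets $\{x\in B_2:h>c\}$ have relative perimeter tending to $0$. They occupy at most half of $B_2$, so their Lebesgue measure tends to $0$ by the relative isoperimetric inequality. Hence $T(f\,dx_1\wedge\dots\wedge dx_n)=0$ for every $f$, and Fu's theorem gives $T=0$.

There is no cancellation in this limit. Indeed $\theta$ oscillates by at most $n\pi2^{-\ell}$ on the support of $T_\ell$. After a further extraction it converges there uniformly to a constant $\theta_\infty$. For a cut-off function $\eta\in C^\infty_c(B_2)$ we obtain, with $z=x+iy$,
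\[
\int_{\Sigma_2\cap\{h>c\}}\eta\ dvol_\Sigma=T_\ell\big(\eta\,\Re(e^{-i\theta_\infty}dz_1\wedge\dots\wedge dz_n)\big)+o(1)\longrightarrow0\ .
\]
This proves (\ref{small}).

Finally let $v=v_{2\ell}$. On $\{v>0\}$ the mean curvature has length $|\nabla^\Sigma\theta|\le n\pi|\nabla^\Sigma v|$. For $p\ge2$ and a cut-off function $\eta(x)$ with $0\le\eta\le1$, subharmonicity gives
\[
\int_\Sigma\eta^2v^{p-2}|\nabla^\Sigma v|^2\le\frac4{(p-1)^2}\int_\Sigma v^p|\nabla^\Sigma\eta|^2\ .
\]
We apply the Sobolev inequality of Michael and Simon \cite{MS} to $\eta^2v^p$. Using the last inequality and $v\le1$, we get
\[
\big\|\eta^2v^p\big\|_{L^{n/(n-1)}(\Sigma)}\le C(n)\,\|D\eta\|_\infty\int_{\Sigma\cap\,\mathrm{supp}\,\eta}v^p\ .
\]
Moser's iteration gives $\sup_{\Sigma_{1/2}}v^2\le C(n)\int_{\Sigma_1}v^2$. By (\ref{small}) the right side is at most $1/4$ for some $\ell=\ell(n,K,M)$. Hence $h\le1-2^{-2\ell-1}$ on $B_{1/2}$, and the lemma is proved.\hfill$\Box$

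\medskip

Under (\ref{growth}), the solutions $R^{-2}u(Rx)$ satisfy the hypotheses of lemma~\ref{lm-osc} for all large $R$, with the same $K$ and $M$. Letting $R\to\infty$ gives
\[
\osc_{\R^n}\theta\le(1-\varepsilon)\,\osc_{\R^n}\theta\ .
\]
Since $|\theta|<n\pi/2$, the oscillation is finite, and so it is zero. Theorem~\ref{th-liou} is proved.\hfill$\Box$

\end{document}
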